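\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Aff}{\mathbf{A}}
\newcommand{\Pro}{\mathbf{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Forms in many variables are isotropic over rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Panin and Pimenov \cite{PP} pass from a rational point of a smooth quadric to a point over a regular semi-local ring. We produce points over rings for any number of equations of any degree in sufficiently many variables. The ring need not be regular or semi-local.

Let $R$ be a Noetherian ring of dimension at most $d$. Suppose that diagonal forms of degree at most $e$ in $b$ variables have non-trivial zeros over all residue fields of $R$. For a regular domain it is enough to require this of the fraction field. We show that $r$ polynomials of degree at most $e$, whose rank at every maximal ideal is at least $N(d,e,b,r)$, have a common zero over $R$. Moreover, every smooth zero modulo an ideal lifts to $R$.

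This carries the theorems of Tsen--Lang and Brauer, with strong approximation, from fields to all finitely generated algebras over algebraically closed or finite fields.
\end{abstract}

\section{Introduction}

Fix integers $d\ge 0$ and $e,b\ge 2$. Call a commutative ring $R$ \emph{admissible} if it is Noetherian of dimension at most $d$ and if, for every prime $\p$ and every $2\le f\le e$, each form $a_1x_1^f+\dots+a_bx_b^f$ over $k(\p)$ has a non-trivial zero. Quotients and localizations of admissible rings are admissible.

A \emph{system} is a finite family $P=(P_1,\dots,P_r)$ in $R[x_1,\dots,x_n]$ with assigned degrees $1\le e_i\le e$, where $\deg P_i\le e_i$. A zero $x\in R^n$ of $P$ is \emph{smooth} if the differential $dP_x:R^n\to R^r$ is surjective. Let $F_i$ be the homogeneous part of $P_i$ of degree $e_i$. Its \emph{polarization} is the symmetric multilinear form
$$T_i(w_1,\dots,w_{e_i})=\text{the coefficient of }y_1\cdots y_{e_i}\text{ in }F_i(\textstyle\sum y_jw_j).$$

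Let $T$ be an $f$-linear form over an algebraically closed field. For $f\ge2$ put
$$\rk T=\operatorname{codim}\{(w_1,\dots,w_{f-1}) : T(w_1,\dots,w_{f-1},-)=0\}.$$
This is the geometric rank of \cite{Sch}, \cite{KMZ}. For $f=1$ put $\rk T=\infty$ if $T\ne0$ and $\rk T=0$ otherwise. The \emph{rank} of a family of multilinear forms is the least rank of a non-trivial linear combination of members of the same degree. The \emph{rank of $P$ at $\p$} is the rank of $(T_1,\dots,T_r)$ over $\overline{k(\p)}$. For one quadratic form this is the rank of the polar form.

The word \emph{large} will mean larger than a bound that depends only on $d,e,b$ and on those of the integers $r,m,\mu,\rho$ that occur in the statement. The bound never depends on $R$, $n$ or $P$.

\begin{prop}
\label{Univ}
Let $R$ be admissible, and let $P$ be a system of $r$ polynomials of large rank at every maximal ideal. Let $Q_i\in R[y_1,\dots,y_m]$ satisfy $\deg Q_i\le e_i$. Then there are $v_0,\dots,v_m\in R^n$ with
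$$P_i(v_0+y_1v_1+\dots+y_mv_m)=Q_i(y)\qquad(1\le i\le r).$$
If $P_i$ and $Q_i$ are forms of degree $e_i$ for all $i$, one may take $v_0=0$.
\end{prop}

This Proposition leads to our main result.

\begin{thm}[Main]
Let $R$ be admissible, and let $P$ be a system of $r$ polynomials of large rank at every maximal ideal. Then $P$ has a smooth zero over $R$. For every ideal $I\subset R$, each smooth zero of $P$ over $R/I$ lifts to a smooth zero over $R$.
\end{thm}

For $v\in R^n$, let $P^v$ be the system formed by the homogeneous components of degrees $1,\dots,e_i$ of the polynomials $P_i(v+x)$.

\begin{proof}[Proof of Main Theorem]
The first assertion is the case $I=R$ of the second. The hypotheses pass to quotients of $R$. By induction on the number of generators of $I$, we may therefore assume that $I=aR$. Put $A=R[1/a]$.

Lift the given zero to $u\in R^n$. Choose $w_1,\dots,w_r\in R^n$ such that $dP_u(w_j)$ is the $j$-th basis vector modulo $a$. Write $tw=\sum t_jw_j$ and expand
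$$P_i(u+tw+x)=P_i(u+tw)+\sum_{g\ge1,\ g+|\alpha|\le e_i}t^\alpha\,\Phi_{i,g,\alpha}(x),$$
where $\Phi_{i,g,\alpha}$ is a form of degree $g$. These forms make up the system $\Phi=(\cdots((P^u)^{w_1})\cdots)^{w_r}$. Apply Lemma \ref{Position} from Appendix B $r+1$ times. It lets us change $u,w_1,\dots,w_r$ within their classes modulo $a$ so that $\Phi$ has large rank at every prime of $A$.

By Proposition \ref{Univ} over $A$, there is a linear map $L:A^r\to A^n$ such that $\Phi_{i,1,0}(Ly)=y_i$ and all other forms $\Phi_{i,g,\alpha}(Ly)$ vanish identically. Thus $P(u+tw+Ly)=P(u+tw)+y$. Replace $y$ by $a^ky$ with $k$ sufficiently big. This clears the denominators of $L$. It also kills any $a$-torsion in the identity, since such torsion can occur only in terms involving $y$. We obtain a linear map $L':R^r\to R^n$ and an identity over $R$,
\begin{equation}
\label{linear}
P(u+tw+L'y)=P(u+tw)+a^ky.
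\end{equation}

Modulo $a$, the map $t\mapsto P(u+tw)$ vanishes at $t=0$ and has invertible Jacobian there. Hensel's lemma over $R/a^{k+1}$ gives $t\in aR^r$ with $P(u+tw)\in a^{k+1}R^r$. Choose $y\in aR^r$ so that the right side of (\ref{linear}) vanishes. Then $x=u+tw+L'y$ is a zero of $P$ congruent to $u$ modulo $a$. The congruence shows that $dP_x$ is surjective at primes containing $a$. At the other primes it is surjective because $dP_x\circ L'=a^k\cdot\mathrm{id}$.
\end{proof}

We record three consequences. The first passes from the fraction field to the ring, as in Colliot-Th\'el\`ene's conjecture on quadrics.

\begin{cor}[Main1]
\label{Main1}
Let $R$ be a regular domain of dimension at most $d$ with $e!\in R^\times$. Suppose that all diagonal forms of degrees $2,\dots,e$ in $b$ variables have non-trivial zeros over its fraction field. Let forms $F_1,\dots,F_r$ of degrees between $2$ and $e$ define a smooth $R$-scheme $Z\subset\Pro^{n-1}_R$ of relative codimension $r$.

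If $n$ is large, the $F_i$ have a common unimodular zero, and every unimodular zero over a quotient $R/I$ lifts to one over $R$. In particular, $Z(R)\to Z(R/I)$ is surjective when $R$ is semi-local. The same conclusions hold over every admissible ring with $e!\in R^\times$.
\end{cor}

\begin{proof}
A regular local ring is dominated by a valuation ring with the same fraction field and residue field. Lift a diagonal form from $k(\p)$ to $R_\p$, and specialize a rational zero through such a valuation ring. This shows that $R$ is admissible.

Over $\overline{k(\p)}$, let $F$ be a non-trivial combination of the $F_i$ of degree $f$, and let $T$ be its polarization. By smoothness, the cone $Y=\{dF=0\}$ meets $\{F_1=\dots=F_r=0\}$ only at the origin. Hence $\dim Y\le r$. Since $T(w,\dots,w,-)=(f-1)!\,dF_w$, the cone defining $\rk T$ meets the diagonal in $Y$. Thus $\rk T\ge n-r$. Finally, the smooth zeros of the system are exactly its unimodular zeros.
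\end{proof}

\begin{cor}[Main2]
The Main Theorem applies to every localization of a finitely generated algebra of dimension at most $d$ over a $C_i$-field, with a bound depending only on $d,e,i,r$. In particular it applies to finitely generated algebras over algebraically closed fields and over finite fields.
\end{cor}

\begin{proof}
The residue fields are $C_{i+d}$ by \cite{La}, \cite{Na}. Take $b=e^{i+d}+1$.
\end{proof}

\begin{cor}[Main3]
Let $k$ be algebraically closed or finite. Let $Z\subset\Aff^n_k$ be the variety of smooth zeros of a system of $r$ polynomials whose rank is large in terms of $d,e,r$. Let $S$ be an affine $k$-scheme of finite type with $\dim S\le d$. Then every morphism from a closed subscheme of $S$ to $Z$ extends to $S$. If $\dim S<d$, any two morphisms $S\to Z$ are joined by a morphism $S\times\Aff^1\to Z$.
\end{cor}

\begin{proof}
Apply the Main Theorem to $k[S]$, and to $k[S][t]$ with $I=(t^2-t)$.
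\end{proof}

The theorem on quadrics in \cite{PP} has been extended in \cite{Scu} and \cite{PG}, and to all regular semi-local domains containing $1/2$ in \cite{Tu}. The argument of \cite{PP} uses a transitive group action and Springer's theorem, which are not available for general complete intersections. Quadratic spaces of large Witt index over singular rings were treated by Ojanguren \cite{Oj}.

Over fields, the existence of zeros goes back to Brauer \cite{Br}, Tsen and Lang \cite{La}. Field versions of Proposition \ref{Univ} are due to Kazhdan--Ziegler \cite{KZ} and Bik--Draisma--Snowden \cite{BDS}. In dimension one, integral points and approximation have been obtained by the circle method \cite{Bi}, \cite{Sch}, \cite{Sk} and by deforming rational curves \cite{CZ}. We know of no earlier result of this kind in higher degree for general rings of dimension at least two. Our proof combines Brauer's reduction to diagonal forms with an induction on heights of the kind used in Serre's splitting theorem.

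The result has limits. Our bounds are enormous, and real residue fields are excluded. It does not contain the theorem of \cite{PP}, which holds in every rank. It does not settle the conjecture on projective homogeneous schemes recalled in \cite{PG}. The bound in Corollary (Main2) must grow at least exponentially in $d$: over $\mathbf C[t_1^{\pm1},\dots,t_d^{\pm1}]$, the form $\sum_{0\le\alpha_j<e}t^\alpha x_\alpha^e$ has rank $e^d$ and no non-trivial zero.

\begin{proof}[Proof of Proposition \ref{Univ}]
The hypothesis on residue fields enters through the following Lemma.

\begin{lem}
\label{Diagonal}
Let $R$ be admissible, let $2\le f\le e$, and put $k=(d+1)sb^s$. Let $D:R^k\to R^s$ be given by $s$ diagonal forms of degree $f$. There is a linear map $\ell:R^k\to R^s$ such that $D+\ell$ is surjective.
\end{lem}

\begin{proof}
Over a residue field, $s$ diagonal forms of degree $f$ in $b^s$ variables have a common non-trivial zero. Indeed, divide the variables into $b$ equal sets. By induction, each set supports a non-trivial zero of the first $s-1$ forms. On the span of these $b$ vectors, those forms vanish and the last form is diagonal.

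Divide the $k$ variables into groups numbered $0,\dots,d$. Divide each group into $s$ blocks of size $b^s$. We construct $\ell$ group by group, together with ideals $0=J_0\subset\dots\subset J_{d+1}$ such that
\begin{itemize}
\item[(i)] every prime containing $J_j$ has height at least $j$;
\item[(ii)] every element of $J_{j+1}R^s$ is congruent modulo $J_j$ to a value of $D+\ell$ on the $j$-th group.
\end{itemize}

Suppose that $J_j$ is given. If $J_j=R$, put $J_{j+1}=R$ and $\ell=0$ on the $j$-th group. Otherwise, the total ring of fractions of $R/\sqrt{J_j}$ is a finite product of residue fields of $R$. Clearing denominators, we find for $1\le h\le s$ a vector $z_h$ supported on the $h$-th block of the group, with $D(z_h)\in\sqrt{J_j}\,R^s$, and non-zero modulo each minimal prime of $J_j$.

By prime avoidance, there is a linear form $\lambda_h$ on this block such that $\lambda_h(z_h)$ lies in none of those primes. After multiplying each $\lambda_h$ by the values of the others, we may assume that all $\lambda_h(z_h)$ equal the same element $\beta$. On the $j$-th group put $\ell=(\lambda_1,\dots,\lambda_s)$. For $t\in R^s$ we have
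$$(D+\ell)\Big(\beta\sum_h t_hz_h\Big)=\beta^2\Big(t+\beta^{f-2}\sum_h t_h^fD(z_h)\Big).$$
Modulo $J_j$, the map in the last brackets differs from the identity by a polynomial map with nilpotent coefficients. It is therefore surjective on $(R/J_j)^s$. So $J_{j+1}=J_j+\beta^2R$ satisfies (i) and (ii).

By (i), $J_{d+1}=R$. Given $c\in R^s$, use (ii) to subtract successively values on the groups $d,d-1,\dots,0$. The final remainder lies in $J_0R^s=0$. Since $D+\ell$ is additive on vectors with disjoint supports, $c$ is a value of $D+\ell$.
\end{proof}

For $S=\{j_1,\dots,j_f\}$, write $T(w_S)=T(w_{j_1},\dots,w_{j_f})$. Call a family of symmetric multilinear forms $T_i$ of degrees $e_i$ \emph{$m$-free} if, over every $R$-algebra, the values
$$T_i(w_S),\qquad S\subset\{1,\dots,m\},\quad |S|=e_i,$$
can be prescribed arbitrarily and simultaneously by a choice of $w_1,\dots,w_m$. A system is $m$-free if its polarizations are. By Lemma \ref{Free} from Appendix A, we may assume that $P$ is $M$-free with $M$ large.

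For $1\le f\le e$, consider the following assertion.
\begin{itemize}
\item[$(S_f)$] Over an admissible ring, an $M$-free system of $r$ polynomials of degrees at most $f$ defines a surjection $R^n\to R^r$ whenever $M$ is large.
\end{itemize}

\begin{lem}
\label{Step}
Assume $(S_f)$. Let $R$ be admissible, and let $P$ be an $M$-free system of $r$ polynomials with all $e_i\le f+1$ and $M$ large. Let $c_i\in R$ be given for the indices with $e_i\le f$. Then there is $v\in R^n$ such that $P_i(v)=c_i$ for these indices and $P^v$ is $m$-free.
\end{lem}

\begin{proof}
Given vectors $u_1,\dots,u_\mu$, define
\begin{equation}
\label{K}
K_{i,S}(v)=\text{the coefficient of }\prod_{j\in S}y_j\text{ in }P_i\Big(v+\sum_j y_ju_j\Big).
\end{equation}
Thus $K_{i,\emptyset}=P_i$. For $|S|=g\ge1$, this is the value at $u_S$ of the polarization of the degree $g$ component of $P_i(v+x)$. As a polynomial in $v$, it has degree at most $e_i-g$. For $g=e_i$ it is the constant $T_i(u_S)$.

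By Lemma \ref{Certificate}, for a suitable $\mu$ the system $P^v$ is $m$-free as soon as the $K_{i,S}(v)$ with $1\le|S|\le e_i$ take certain fixed values. Use Lemma \ref{Auxiliary} to choose the $u_j$ so that the constants take these values and the system $(K_{i,S})_{|S|<e_i}$ is $M'$-free with $M'$ large. The remaining conditions on $v$, including $P_i(v)=c_i$, prescribe the values of distinct members of this system of degree at most $f$. They can be met by $(S_f)$.
\end{proof}

We shall iterate this Lemma for a system of forms $F$. The members of $(\cdots(F^{v_1})\cdots)^{v_j}$ are the forms
$$F_{i,\alpha}(x)=\text{the coefficient of }y^\alpha\text{ in }F_i(y_1v_1+\dots+y_jv_j+x),\qquad|\alpha|<e_i.$$
The value $F_{i,\alpha}(v_{j+1})$ is the coefficient of $y^\alpha y_{j+1}^{e_i-|\alpha|}$ in $F_i(\sum_{l\le j+1}y_lv_l)$. Thus $(S_f)$ has the following consequence for a sufficiently free system of forms of degrees at most $f+1$.
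\begin{itemize}
\item[$(*)$] One can choose any fixed number of vectors $v_1,v_2,\dots$ in succession. When choosing $v_j$, one may prescribe all coefficients of monomials involving $y_j$ in the forms $F_i(\sum_{l\le j}y_lv_l)$, except the coefficients of $y_j^{f+1}$. The prescribed values may depend on the earlier vectors.
\end{itemize}

We now prove $(S_f)$ by induction. The case $f=1$ follows from $1$-freeness. Let $f\ge2$ and assume $(S_{f-1})$. If $P^v$ is surjective, then so is $P$. By Lemma \ref{Step}, it is therefore enough to treat a sufficiently free system of forms $F$. Number them so that $F_1,\dots,F_s$ are those of degree $f$. We wish to solve $F_i(x)=c_i$ for all $i$.

Let $k$ be as in Lemma \ref{Diagonal}. By $(*)$ for $f-1$, choose $v_1,\dots,v_k$ so that $F_i(\sum y_lv_l)$ is a diagonal form $D_i(y)$ for $i\le s$ and vanishes for $i>s$. Choose $\ell$ such that $D+\ell$ is surjective. Then choose one more vector $v_{k+1}$ so that
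$$F_i\Big(\sum_{l\le k}y_lv_l+zv_{k+1}\Big)=
\begin{cases}
D_i(y)+z^{f-1}\ell_i(y)+z^fF_i(v_{k+1}),& i\le s,\\
c_iz^{e_i},& i>s.
\end{cases}$$
Put $z=1$ and solve $D_i(y)+\ell_i(y)=c_i-F_i(v_{k+1})$ for $i\le s$. This proves $(S_f)$.

Finally, apply Lemma \ref{Step} with $f=e$. It gives $v_0$ such that $P(v_0)=Q(0)$ and $P^{v_0}$ is as free as we need. For $f=e$ there are no exceptions in $(*)$. Hence we can choose $v_1,\dots,v_m$ so that each member of $P^{v_0}$ restricts to the corresponding homogeneous component of $Q_i$. When the $P_i$ and $Q_i$ are forms, apply $(*)$ to $P$ itself.
\end{proof}

\section{Appendix A: Freeness Lemmas}

In this appendix $R$ need not be admissible. We use four elementary properties of rank.
\begin{itemize}
\item[(a)] $\rk(T+T')\le\rk T+\rk T'$.
\item[(b)] Pulling back the arguments along linear maps does not increase rank.
\item[(c)] For a family depending on a point of a Noetherian scheme, the locus where the rank is less than $\rho$ is closed.
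\item[(d)] The diagonal form $\sum_{h=1}^{\rho}x_{1h}\cdots x_{fh}$ has rank at least $\rho$.
\end{itemize}
Properties (a) and (b) follow from the dimension inequality for intersections, since every component of a cone contains the origin. For (c), use semicontinuity of fibre dimension at the origin and properness of the projective space of linear combinations. Property (d) is a direct calculation.

By (b) and (d), an $e\rho$-free family has rank at least $\rho$ at every prime. Indeed, on disjoint groups of $\rho$ vectors, we can make any chosen member diagonal and all the others zero.

\begin{lem}
\label{Certificate}
Given $m$ and degrees $e_1,\dots,e_r$, there are $\mu$ and constants $\gamma_{i,\Sigma}\in\{0,1\}$ with the following property. If vectors $u_1,\dots,u_\mu\in R^n$ satisfy $T_i(u_\Sigma)=\gamma_{i,\Sigma}$ whenever $|\Sigma|=e_i$, then the family $(T_i)$ is $m$-free.
\end{lem}

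\begin{proof}
Index the vectors by triples $(i,S,j)$, where $S\subset\{1,\dots,m\}$, $|S|=e_i$ and $j\in S$. Put $\gamma_{i,\Sigma}=1$ exactly when $\Sigma=\{(i,S,j):j\in S\}$ for some $S$. Given values $c_{i,S}$ in an $R$-algebra, put
$$w_j=\sum_{(i,S):\,j\in S}\theta_{i,S,j}\,u_{i,S,j},$$
where $\theta_{i,S,j}=c_{i,S}$ if $j=\min S$, and $\theta_{i,S,j}=1$ otherwise. Different $w_j$ involve disjoint sets of indices. Expanding gives $T_i(w_S)=c_{i,S}$.
\end{proof}

\begin{lem}
\label{Auxiliary}
Let $P$ be an $M$-free system of $r$ polynomials with $M$ large. One can choose $u_1,\dots,u_\mu$ so that the $T_i(u_S)$ with $|S|=e_i$ have prescribed values and the system $(K_{i,S})_{|S|<e_i}$ of (\ref{K}), with degrees $e_i-|S|$, is $m$-free.
\end{lem}

\begin{proof}
The polarization attached to $K_{i,S}$ is $T_i(u_S,-)$. Choose the $u_j$ together with further vectors $u'_j$. For $S'\ne\emptyset$, prescribe $T_i(u_S,u'_{S'})$ as required by Lemma \ref{Certificate} for the family $(T_i(u_S,-))$. For $S'=\emptyset$, prescribe the given values. These conditions concern distinct triples $(i,S,S')$, so $M$-freeness allows all of them.
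\end{proof}

We need two published results. The first is a special case of \cite[Theorem 2.1]{GLL}.

\begin{thm}[Gabber--Liu--Lorenzini]
\label{Avoid}
Let $R$ be Noetherian of dimension at most $d$, and let $B\subset\Aff^n_R$ be locally closed. Suppose that every fibre $B_\p$ has codimension greater than $d$ and misses a $k(\p)$-rational point. Then some section of $\Aff^n_R$ is disjoint from $B$.
\end{thm}

Here the empty set has infinite codimension. Our hypothesis implies $\dim B<n$, which is the dimension condition in \cite{GLL}.

For a multilinear form $T$ over $\mathbf F_q$, let $\operatorname{bias}T$ be the average of $\psi\circ T$, where $\psi$ is a non-trivial additive character.

\begin{thm}[\cite{BL}, \cite{Mi}]
\label{Bias}
For $f\ge2$ and $t\ge0$ there is $C(f,t)$, independent of $q$, with the following property. An $f$-linear form over $\mathbf F_q$ of bias at least $q^{-t}$ is a sum of at most $C(f,t)$ products of two multilinear forms in complementary non-empty sets of arguments.
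\end{thm}

Each such product has rank at most one. By (a), the form then has rank at most $C(f,t)$.

\begin{lem}
\label{Free}
Let $R$ be Noetherian of dimension at most $d$. A family $\mathcal T$ of $r$ symmetric multilinear forms of degrees at most $e$, of large rank at every maximal ideal, is $m$-free.
\end{lem}

\begin{proof}
By (c), the rank is large at every prime. By Lemma \ref{Certificate}, after increasing $m$ it suffices to prescribe values over $R$ itself.

First suppose that $R=\mathbf F_q$. Let $s$ be the number of values $T_i(w_S)$ to be prescribed. Consider a non-trivial combination $\Theta=\sum\lambda_{i,S}T_i(w_S)$. Choose $S$ of greatest size for which some $\lambda_{i,S}\ne0$. If the vectors outside $S$ are fixed, then $\Theta$ is multi-affine in the remaining vectors, with top part $T=\sum_i\lambda_{i,S}T_i$. Applying Cauchy--Schwarz once in each remaining vector gives
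$$|\text{average of }\psi\circ\Theta|\le(\operatorname{bias}T)^{1/2^{|S|}}.$$
For $|S|=1$ the right side is zero. Otherwise it is less than $q^{-s}$ by Theorem \ref{Bias}, since $\rk T$ is large. Fourier inversion shows that all $q^s$ collections of values occur.

Now let $R$ be general. For $w\in R^n$, let $\mathcal T[w]$ consist of $\mathcal T$ and the forms $T(w,-)$ for $T\in\mathcal T$ of degree at least two.

\emph{Claim.} If $\mathcal T$ has large rank everywhere, one can choose $w$ so that the linear members of $\mathcal T$ take prescribed values at $w$, and $\mathcal T[w]$ has rank at least $\rho$ everywhere.

Applying the Claim $m$ times proves the Lemma. Indeed, after $j$ steps the linear members are the $T_i(w_S,-)$ with $S\subset\{1,\dots,j\}$ and $|S|=e_i-1$.

To prove the Claim, let $B\subset\Aff^n_R$ be the closed set where $\mathcal T[w]$ has rank less than $\rho$. Suppose that a geometric fibre of $B$ has codimension at most $d+r$. The combinations witnessing small rank range over finitely many projective spaces of dimension less than $r$. Hence one fixed combination $T'(w,-)+T''$ has rank less than $\rho$ for all $w$ in a non-empty closed set $Y$ of codimension less than $d+2r$. Here $T'$ and $T''$ are combinations of members of $\mathcal T$ of consecutive degrees.

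The combination $T'$ is non-trivial, since otherwise $T''$ would contradict the rank hypothesis. Fix $w'\in Y$. By (a), $\rk T'(w-w',-)<2\rho$ for all $w\in Y$. When $T'$ is bilinear, this means $T'(w-w',-)=0$. In either case, counting dimensions over the first argument gives $\rk T'<d+2r+2\rho$. This is a contradiction. So all fibres of $B$ have codimension greater than $d+r$.

The linear members of $\mathcal T$ are independent at every prime. Their prescribed values therefore define a coset $W$ of a direct summand of $R^n$ of corank at most $r$. The fibres of $B\cap W$ have codimension greater than $d$ in $W$.

Each fibre of $W$ has a rational point outside $B$. This is clear over an infinite field. Over a finite field, $\mathcal T$ is as free as we need by the first part of the proof. We can then choose $w$ and auxiliary vectors $u_j$ with the prescribed linear values at $w$, and with $T(u_S)$ and $T(w,u_S)$ as required by Lemma \ref{Certificate} to make $\mathcal T[w]$ an $e\rho$-free family.

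Apply Theorem \ref{Avoid} to the preimage of $B$ under an affine-linear surjection $R^n\to W$. This proves the Claim.
\end{proof}

\section{Appendix B: a general position lemma}

The first Lemma is a geometric form of Weyl's differencing argument; compare \cite{Bi}, \cite{Sch}.

\begin{lem}
\label{Fibres}
Let $K$ be a system of $s$ polynomials over an algebraically closed field, of rank at least $2^es$. Then every fibre of $K:\Aff^n\to\Aff^s$ has codimension at least $s$.
\end{lem}

\begin{proof}
Suppose that a component of a fibre has codimension less than $s$. The differentials $dK_i$ are linearly dependent along it. The possible relations form $\Pro^{s-1}$, so one non-trivial combination $\sum\lambda_i\,dK_i$ vanishes on a variety $Y$ of codimension at most $2s-2$.

Let $f$ be the greatest degree with some $\lambda_i\ne0$. Let $F$ be the degree $f$ part of $\sum\lambda_iK_i$, and let $T$ be its polarization. If $f=1$, then $T=0$, a contradiction. If $f\ge2$, the partial derivatives of $F$ vanish on the cone at infinity $C$ of $Y$, which has the same dimension as $Y$.

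The tuples $(w_1,\dots,w_{f-1})$ all of whose non-empty subset sums lie in $C$ form a cone of codimension at most $(2^{f-1}-1)(2s-2)<2^es$. On this cone,
$$T(w_1,\dots,w_{f-1},-)=\sum_{S\subset\{1,\dots,f-1\}}(-1)^{f-1-|S|}\,dF_{\sum_{j\in S}w_j}=0.$$
This contradicts the rank hypothesis.
\end{proof}

\begin{lem}
\label{Position}
Let $R$ be admissible, let $a\in R$ and $u\in R^n$. Let $P$ be a system of $r$ polynomials of large rank at every prime not containing $a$. Then there is $v\in u+aR^n$ such that $P^v$ has rank at least $\rho$ at all these primes.
\end{lem}

\begin{proof}
Let $B\subset\Aff^n_{R[1/a]}$ be the closed set of those $v$ for which $P^v$ has rank less than $\rho$. We shall apply Theorem \ref{Avoid} to
$$\{y:u+ay\in B\}\subset\Aff^n_{R[1/a]}\subset\Aff^n_R.$$
It suffices to check the two conditions on the fibre of $B$ over a residue field $\kappa$ of $R[1/a]$.

By Lemma \ref{Free}, the system $P$ is as free as we need over $\kappa$. Lemma \ref{Step} with $f=e$ gives $v\in\kappa^n$ such that $P^v$ is $e\rho$-free. This is a rational point outside $B$.

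To bound the codimension, pass to $\bar\kappa$. Let $r'=\sum e_i$, and number the members of $P^v$ from $1$ to $r'$. A \emph{frame} will mean $e$ groups of $r'\rho$ vectors each. Evaluate the polarization of a member of degree $g$ on one vector from each of the first $g$ groups. This gives a $g$-linear form on $\bar\kappa^{r'\rho}$. Its coefficients are among the polynomials $K_{i,S}(v)$ of (\ref{K}), and they are constant when $g=e_i$.

Call the resulting family \emph{standard} if its $l$-th member is
$$\sum_{(l-1)\rho<h\le l\rho}x_{1h}\cdots x_{gh}.$$
By (b) and (d), the standard family has rank at least $\rho$.

Use Lemma \ref{Auxiliary} to choose $d+1$ frames with two properties. The constant coefficients have their standard values. The other coefficients, say $s$ for each frame, together form a system
$$K:\Aff^n\to(\Aff^s)^{d+1}$$
of large rank. By (c), there is an open neighbourhood $O\subset\Aff^s$ of the standard values on which the resulting family has rank at least $\rho$. If the coefficients of even one frame lie in $O$, then (b) shows that $P^v$ has rank at least $\rho$. Hence
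$$B_{\bar\kappa}\subset K^{-1}\big((\Aff^s\setminus O)^{d+1}\big).$$
By Lemma \ref{Fibres}, this set has codimension at least $d+1$.
\end{proof}

\end{document}
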